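# Uniform ℓ₂/ℓ₁ sparse recovery in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a matrix Φ with O(k log(n/k) log log k) rows from which every x ∈ ℝⁿ can be recovered, with the ℓ₂/ℓ₁ error guarantee of basis pursuit, in time k·polylog n. One matrix works for all signals. The decoder uses its own random coins, and a deterministic version runs in time k^{3/2}·polylog n. The number of rows is within a factor log log k of the lower bound. The best previous sublinear-time scheme with this guarantee, from 2007, uses k·polylog n rows and k²·polylog n time. For the ℓ_p/ℓ₁ guarantee with any p < 2, we obtain the optimal O(k log(n/k)) rows and time k^{1+β}·polylog n, for any β > 0.

## 1. Introduction

Let $\sigma_k(x)$ be the $\ell_1$ norm of $x\in\mathbb R^n$ after its $k$ entries of largest magnitude are deleted. The $\ell_p/\ell_1$ recovery problem asks for a matrix $\Phi$ and a decoder that computes, from $\Phi x$, an $O(k)$-sparse vector $\hat x$ with

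$$\|x-\hat x\|_p\le O(k^{1/p-1})\,\sigma_k(x).\tag{1}$$

The case $p=2$ is the classical guarantee of compressed sensing [CRT, Don]. By Hölder's inequality it implies the cases $1\le p<2$. Even $p=1$ requires $\Omega(k\log(n/k))$ rows [DIPW]. The aim of sublinear-time compressed sensing is to bring both the number of rows and the decoding time close to this bound.

Iwen [Iwe] obtained an $\ell_2/\ell_1$ guarantee with $O(k\log k\log n)$ rows and time in the *for-each* model, where $\Phi$ is random and independent of $x$. He asked whether $O(k\log n)$ is possible. Following [GLPS12, NS], Fischer and Nakos [FN] achieved this bound, even for the $\ell_2/\ell_2$ guarantee.

We study the *for-all* model, in which one fixed matrix must work for every $x$. This is the model of [CRT, Don], and much less is known in it. The table lists the best results known to me, for constant approximation factors. Constant factors are omitted, $\tilde O$ hides powers of $\log n$, and $\beta,\gamma>0$ are arbitrary constants.

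| Source | $p$ | Rows | Decoding time |
|---|---|---|---|
| [CRT, Don] | 2 | $k\log(n/k)$ | $\mathrm{poly}(n)$ |
| Gilbert, Strauss, Tropp, Vershynin [GSTV] | 2 | $k\log^{O(1)}n$ | $\tilde O(k^2)$ |
| Porat, Strauss [PS] | 1 | $k\log(n/k)$ | $k(n/k)^\beta$ |
| Gilbert, Li, Porat, Strauss [GLPS17] | 1 | $k\log n\,(\log n/\log k)^\gamma$ | $\tilde O(k^{1+\beta})$ |
| Li, Nakos [LN] | 1 | $k\log n$ | $\tilde O(k^3)$ |
| **Theorem 1** | 2 | $k\log(n/k)\log\log k$ | $\tilde O(k)$; deterministic $\tilde O(k^{3/2})$ |
| **Theorem 2** | any $p<2$ | $k\log(n/k)$ | $\tilde O(k^{1+\beta})$; deterministic $\tilde O(k^{3/2+\beta})$ |

The sublinear-time schemes with optimal row counts treat only $p=1$, and [GLPS17] singles out $p=2$ as the harder problem.

**Theorem 1.** For all $1\le k\le n$ there is a matrix $\Phi\in\{0,\pm1\}^{m\times n}$ with
$$m=O\big(k\log(2n/k)\log\log(4k)\big)$$
and the following property. For every $x\in\mathbb R^n$, an $O(k)$-sparse vector $\hat x$ with
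$$\|x-\hat x\|_2\le O(k^{-1/2})\,\sigma_k(x)$$
can be computed from $\Phi x$

1. in time $\tilde O(k)$, with probability at least $1-n^{-2}$ over the decoder's coins;
2. deterministically in time $\tilde O(k^{3/2})$.

In both parts the matrix is fixed, and $x$ may depend on it arbitrarily.

**Theorem 2.** Fix $1\le p<2$ and $0<\beta\le1$. Theorem 1 holds with guarantee (1), with $m=O(k\log(2n/k))$ rows, and with running times $\tilde O(k^{1+\beta})$ and $\tilde O(k^{3/2+\beta})$. The constants depend on $p$ and $\beta$.

The matrices have $\tilde O(\sqrt k)$ nonzero entries per column. They can be made binary by splitting each row into its positive and negative parts. They come from a random construction that succeeds with probability at least $1-1/n$ and produces a description of $\Phi$ in time $\mathrm{poly}(k,\log n)$. The decoder has random access to this description. As usual, arithmetic on measurements has unit cost.

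I do not know whether the factor $\log\log k$ in Theorem 1 can be removed.

### Ideas

We use hashing with random signs and medians [CCF], inside the usual loop that repeatedly reduces the number of unrecovered coordinates [GLPS12, PS]. There are three further ingredients.

*Buckets that follow an expander walk.* The schemes of [GLPS17, LNNT] link the buckets of a coordinate by storing the names of other buckets. We let successive buckets form a walk on a constant-degree expander. A link then costs $O(1)$ bits, while the buckets remain random enough for a union bound over all signals. Section 3 shows how to follow such a walk despite adversarial errors.

*One noise bound for all scales.* We stack $O(\log\log k)$ sparse matrices, each serving a wide range of sparsities. Stacking matrices for different scales is also used for Euclidean sections in [GLR]. Bounding each scale separately would lose an unbounded factor in the $\ell_2$ error, so Section 5 bounds all scales jointly.

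*Sampling by the decoder.* Subtracting $k$ columns from the whole sketch would cost about $k^{3/2}$. Our decoder reads only a few randomly chosen parts of the sketch. This moves Iwen's sampling of rows from the encoder to the decoder, where it does not affect uniformity.

## 2. Tools

Logarithms written $\log$ are binary, and $[n]=\{0,\dots,n-1\}$. We call coordinates *items*. The letter $C$ denotes absolute constants, which do not depend on $p$, $\beta$, or the constants $R,g_0$ chosen later. We use the following standard facts.

**Expanders** (Margulis, Gabber–Galil; [HLW, §8]). On any square number of vertices there is an explicit 8-regular multigraph whose nontrivial normalized eigenvalues have absolute value at most $5\sqrt2/8$. It is given by four efficiently computable permutations and their inverses.

**Mixing** [HLW, §2]. Suppose a $d$-regular multigraph on $N$ vertices has nontrivial normalized eigenvalues at most $\lambda$ in absolute value. Then the number of ordered edges from $X$ to $Y$ satisfies $e(X,Y)\le d|X||Y|/N+\lambda d\sqrt{|X||Y|}$.

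**Cheeger's algorithm** [HLW, §4]. In a multigraph of maximum degree at most $d$, define the *ratio* of a cut as its number of edges divided by $d$ times the size of its smaller side. If some cut has ratio at most a constant $\phi$, then a cut of ratio at most $3\sqrt\phi$ can be found in deterministic polynomial time. (Add loops to make the graph regular.)

**Codes** (for example [Spi], with padding). There are an integer $c_0$ and a constant $0<\delta_1<1/2$ such that, for every $t$, some code $\{0,1\}^t\to\{0,1\}^{c_0t}$ can be encoded, and decoded from a fraction $\delta_1$ of errors, in polynomial time.

**Multipoint evaluation** [GG, Ch. 10]. A polynomial of degree less than $K$ over a finite field can be evaluated at $K$ points in $K\log^{O(1)}K$ field operations.

Let $B\geq4$ be a power of 4. A *step* is a sequence of ten moves in the expander on $[B]$. It is described by 30 bits and acts as a permutation of $[B]$. A *walk* $(v_1,\dots,v_T)$ is specified by $v_1$ and $T-1$ steps. In a random walk these are uniform and independent. We need the following form of the expander Chernoff bound [Gil].

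**Lemma 3.** For a random walk and fixed sets $U_1,\dots,U_T\subseteq[B]$,
$$\mathbb E\,2^{\#\{t:\,v_t\in U_t\}}\le\exp\Big(2\sum_t|U_t|/B\Big).$$

*Proof.* Work in $L^2$ of the uniform probability measure on $[B]$. Let $Q$ be the transition operator for five moves. For $f_0$ of mean zero, $\|Qf_0\|^2\le(25/32)^5\|f_0\|^2\le\|f_0\|^2/3$.

Let $\Pi_t$ be multiplication by $1+\mathbf 1_{U_t}$. The expectation equals $\langle \mathbf 1,(Q\Pi_1Q)\cdots(Q\Pi_TQ)\mathbf 1\rangle$. Each factor is positive semidefinite. For $f=a\mathbf 1+f_0$,
$$\langle f,Q\Pi_tQf\rangle=\|Qf\|^2+\|\mathbf 1_{U_t}Qf\|^2\le a^2+2a^2\frac{|U_t|}B+3\|Qf_0\|^2\le\Big(1+\frac{2|U_t|}B\Big)\|f\|^2.$$
Multiply the operator norms. ∎

## 3. A code written along a walk

**Lemma 4.** There is an absolute constant $0<\delta<1/2$ with the following property. Let $B\ge4$ and $T$ be powers of 4. To every walk $(v_1,\dots,v_T)$ and message $\mu\in\{0,1\}^{11T}$ one can assign labels $\lambda_1,\dots,\lambda_T\in\{0,1\}^r$, in time $\mathrm{poly}(T,\log B)$, so that the following holds.

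Given any table $F(t,v)\in\{0,1\}^r$, a deterministic algorithm outputs a list. The list contains $(v_1,\mu)$ for every walk and message such that $F(t,v_t)=\lambda_t$ for all but at most $\delta T$ positions $t$.

One can have either

- (a) $r=O(\log\log B)$ and time $B\cdot\mathrm{poly}(T,\log B)$; or
- (b) $r=O(\log(2/\beta))$ and time $B^{1+\beta}\,\mathrm{poly}(T,\log B)$.

The proof first recovers a short segment of the walk by repeated doubling. It then links segments by an expander, as in [GLPS17], and separates the correct segments from the others by a version of the clustering method of [LNNT].

*Proof.* **Encoding.** Let $q$ be the smaller of $T$ and the least power of 4 that is at least $\log B$. Cut the positions into $N=T/q$ consecutive *blocks* of length $q$.

An interval of $\Delta$ positions can *carry* a string of $O(\Delta)$ bits, as follows. Pad and encode the string, cut the codeword into $\Delta$ equal pieces, and append one piece to each label. This adds $O(1)$ bits per label. The string is recoverable when at most $\delta_1\Delta$ of these labels are wrong.

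Fix a small constant $\varepsilon>0$ with $3\varepsilon^{1/4}\le1/320$ and $4\varepsilon^2+\sqrt\varepsilon\le\delta_1$. Put $\delta=\delta_1\varepsilon^2$. If $N>1$, let $H$ be a power of the expander on the $N$ blocks, of constant degree $d$, with nontrivial normalized eigenvalues at most $\varepsilon^2$ in absolute value.

In case (a) put $\Delta_0=1$. In case (b) let $\Delta_0$ be the largest power of 2 not exceeding $\max(1,\beta q/120)$. The labels hold two kinds of information.

1. Every dyadic interval of length $\Delta_0\le\Delta<q$ carries all steps inside its parent interval.
2. Encode $\mu$ together with all steps of the walk, padded to $41T$ bits, and cut the codeword into $N$ equal *chunks*. Each block carries its own chunk. If $N>1$, it also carries the segment of the walk in each of its $H$-neighbours. A segment takes at most $\log B+30q\le31q$ bits.

Thus $r=O(1+\log(q/\Delta_0))$, as claimed.

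For the analysis, fix a walk and message that agree with $F$ as in the statement. Call a block *good* if at most $\delta_1q$ of its labels are wrong. At most $\varepsilon^2N$ blocks are not good.

**Seeds.** A *node* is a block together with a candidate segment on it. Enumerate all dyadic intervals of length $\Delta_0$ and all segments on them. There are $B\,2^{30(\Delta_0-1)}$ segments per interval. This is $B$ in case (a), and at most $B^{1+\beta}$ in case (b) because $q\le4\log B$.

For each choice, read $F$ along the current segment, decode the steps of the parent interval, and extend the segment to the parent. Extension in either direction is possible because steps are permutations. Repeat until the segment fills a block. Call the resulting nodes *seeds*.

The true node of every good block is a seed. Indeed, start at the block and repeatedly pass to the half with fewer errors. Every interval in this chain has error fraction at most $\delta_1$. Starting from the true segment at the bottom of the chain, every decoding therefore succeeds.

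If $N=1$, the only block is good. Decoding the chunk along each seed then finishes the proof. Assume from now on that $N>1$.

**A graph on nodes.** Reading $F$ along a node yields a chunk, and names one node over each neighbouring block. (If decoding fails, use arbitrary values.) Join two nodes if each names the other, with the multiplicity of the corresponding edge of $H$. The resulting graph $G$ has maximum degree at most $d$. The neighbours of a node are computable in time $\mathrm{poly}(T,\log B)$.

Start with the set $Z_0$ of blocks that are not good. Repeatedly add any block having more than $\varepsilon d$ edges of $H$ into the current set. If this set $Z$ reached size $2|Z_0|>0$, then $e(Z,Z)\ge\varepsilon d|Z|$, whereas mixing gives $e(Z,Z)\le3\varepsilon^2d|Z|$.

So the process leaves a set $W$ of at least $(1-2\varepsilon^2)N$ good blocks, each with at least $(1-\varepsilon)d$ edges into $W$. Identify these blocks with their true nodes. Then $G$ and $H$ induce the same graph on $W$. By mixing,
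$$e(X,W\setminus X)\ge(1-2\varepsilon-|X|/N)\,d|X|\qquad(X\subseteq W).\tag{2}$$
Hence balls in this induced graph grow by a factor of at least $1.4$ until their size exceeds $N/2$, and its diameter is at most $C\log N$.

Around each seed, compute the ball of radius $C\log N$ in $G$. Each ball has $N^{O(1)}$ nodes, and the ball around a seed in $W$ contains $W$.

**Splitting.** Apply the following recursive procedure to each ball. Given a set $U$, output it if $|U|\le(1+\sqrt\varepsilon)N$. Otherwise run Cheeger's algorithm on $G[U]$, and abandon $U$ if the cut found has ratio greater than $1/320$. If $U$ is not abandoned, enlarge each side of the cut separately, within $U$:

- first add, simultaneously, all nodes with at least $d/10$ edges into that side;
- then repeatedly add any node with at least $3d/4$ edges into the current set.

Recurse on both enlarged sets.

Suppose the cut has $c$ edges and smaller side $Y$. The first operation adds at most $10c/d$ nodes and leaves a cut of at most $11c$ edges. Each later addition reduces the cut by at least $d/2$. So each side gains at most $32c/d\le|Y|/10$ nodes. The two new sets have sizes at most $1.1|Y|$ and $|U|-0.9|Y|$. Both are smaller than $|U|$, and their squares sum to at most $|U|^2$. The recursion therefore has at most $|U|^2$ leaves and takes polynomial time.

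Now suppose that $W\subseteq U$ and that $U$ is not output. The cut $(W,U\setminus W)$ has at most $\varepsilon dN$ edges and at least $\sqrt\varepsilon N$ nodes on each side. Its ratio is at most $\sqrt\varepsilon$, so $U$ is not abandoned.

One side of the cut found misses only a set $X_0\subseteq W$ with $|X_0|\le N/2$. Let $X\subseteq X_0$ be the part still missing after the first operation. Each node of $X$ has at least $0.8d$ edges into $X_0$. Mixing gives $0.8|X|\le0.5|X|+\varepsilon^2\sqrt{|X|N}$, so $|X|\le N/10$. By (2), the second operation cannot stop while any node of $W$ is missing. Thus one of the two enlarged sets contains $W$. By induction, some output set contains $W$.

**Output.** For each output set, choose over each block one of its nodes, if there is one, and read off the chunks. If the set contains $W$, at most $(4\varepsilon^2+\sqrt\varepsilon)N\le\delta_1N$ chunks are wrong or missing. Decoding then gives $\mu$ and all the steps. Following the steps back from the seed gives $v_1$. ∎

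## 4. The matrix

We prove both theorems together.

- For Theorem 1, put $\alpha=0$ and use Lemma 4(a).
- For Theorem 2, put $\alpha=\min(1/36,\,1/p-1/2)$ and use Lemma 4(b).

**Scales.** Let $R\ge4$ and $g_0\ge4R$ be integer constants, fixed in Section 7. Let $s_0=R^A$ be the least power of $R$ exceeding $k$. Put
$$s_a=s_0R^{-a},\qquad K_a=4Rs_a\quad(0\le a\le A),\qquad \kappa=g_0^{10}s_0=O(k).$$
If $n<\kappa$, the identity matrix proves both theorems. So assume $n\ge\kappa$, and put $\ell=\log(2n/\kappa)\ge1$. Note that $K_a\le\kappa$ for all $a$.

Define $g_{j+1}=g_j^{1.1}$ and $S_j=\kappa g_j^{-10}$. Then $S_0=s_0$ and $S_{j+1}=S_j/g_j$. The matrix has one *group* of rows for each $j$ with $S_j\ge1$. The number $J$ of groups is $O(\log\log 4k)$, and also $J\le\log n$.

The decoder works in rounds $a=1,\dots,A$. Round $a$ *belongs to* the group $j$ for which $S_j/g_j<s_a\le S_j$.

**Writing a label.** Let $r$ be a label length that suffices in Lemma 4 for all $B\le\kappa$. Choose $L=O(r)$ and sets $I_\lambda\subseteq[L]$, for $\lambda\in\{0,1\}^r$, such that
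$$|I_\lambda|=L/2,\qquad |I_\lambda\setminus I_{\lambda'}|\ge L/8\quad(\lambda\ne\lambda').$$
To get these sets, take a greedy binary code of length $L/2$ and relative distance $1/4$, and replace each bit by 01 or 10. Exhaustive search over the labels takes time $\tilde O(1)$.

**One group.** Fix a group and drop the index $j$. Define

- $M=\big\lceil\sqrt{\kappa/\max(1,S/g)}\,\big\rceil$;
- $T$, the least power of 4 that is at least $\ell\log g$;
- $D=MT$;
- $B$, the least power of 4 that is at least $\max\big(Sg^4,\ \kappa\ell g^{-\alpha}/(DL)\big)$.

These definitions give
$$g^5\le M\le2g^{5.5},\qquad M\le2\sqrt\kappa,\qquad B\le\kappa,\qquad BDL\le C\kappa\ell\,\big(g^{-\alpha}+Lg^{-1/2}\log g\big).\tag{3}$$
In particular, $BD\le C\kappa\ell$.

The group consists of $M$ *tracks*. A track has one *cell* $(t,v)$ for each $1\le t\le T$ and $v\in[B]$. Each cell has $L$ rows.

In each track, item $i$ receives a random walk $(v_1,\dots,v_T)$. Lemma 4 assigns labels $\lambda_t$ to this walk and to a message $\mu(i)$ specified below. In cell $(t,v_t)$, column $i$ has independent random signs in the rows of $I_{\lambda_t}$. Its other entries in the track are zero. Different tracks are independent. Thus each item visits $D$ of the $BD$ cells of the group.

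**Number of rows.** Since $\log g_j\ge1.1^j$,
$$\sum_j g_j^{-1/2}\log^2g_j\le C,\qquad\sum_j\log^{-2}g_j\le C.\tag{4}$$
By (3), $m\le C\kappa\ell\,(L+\sum_jg_j^{-\alpha})$. In Theorem 1 the bracket is $O(\log\log4k)$. In Theorem 2 it is bounded in terms of $p$ and $\beta$. Each column has $\tilde O(\sqrt k)$ nonzero entries.

**Messages and storage.** There are two cases.

If $n>\kappa^2$, put $\mu(i)=i$. This takes at most $2\ell\le11T$ bits. In each track, generate the random bits of item $i$ by evaluating $\tilde O(1)$ random polynomials of degree less than $\kappa$ at $i$, over the field of size $2^{\lceil\log n\rceil}$.

If $n\le\kappa^2$, choose all bits independently and store them. Put $\mu(i)=\lfloor i/B\rfloor$, which takes at most $\ell+10\log g\le11T$ bits. For each track, also store an index from pairs $(v_1,\mu)$ to items. The number of items with a given pair is binomial with mean at most 1. So with probability at least $1-1/(2n)$, every pair in every track has $O(\log n)$ items.

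In both cases the description has size $\mathrm{poly}(k,\log n)$, and the following hold:

- the random choices of any $\kappa$ items are fully independent;
- the items with a given pair $(v_1,\mu)$ in a track can be found in time $\tilde O(1)$;
- any $K$ columns of one track can be computed in time $\tilde O(K+k)$.

## 5. The noise bound

For a set $X$ of items, let $\Lambda_c(X)$ be the number of its items that visit cell $c$. For $w\in\mathbb R^n$, let $(\Phi w)_c\in\mathbb R^L$ be the part of $\Phi w$ in cell $c$, and put
$$\eta_c(w)=\|(\Phi w)_c\|_1/L.$$
For a round $a$, let $\nu_a(w)$ be the average of the $s_aD$ largest values $\eta_c(w)$ in the group to which $a$ belongs. Each $\nu_a$ is a seminorm. Finally, put
$$P_K=\{w\in\mathbb R^n:\|w\|_\infty\le1,\ \|w\|_1\le K\}.$$

**Proposition 5.** If $g_0$ is large enough, then with probability at least $1-1/(2n)$ both of the following hold.

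(i) In every group, every set $X$ with $|X|\le gS$ satisfies
$$\sum_c(\Lambda_c(X)-1)_+\le\frac{\delta DS}{16g}.$$

(ii) For every $0\le b\le A$ and every $w\in P_{K_b}$,
$$\sum_{a=1}^A s_a(s_a/\kappa)^\alpha\,(\nu_a(w)-2)_+^2\le CK_b\,(K_b/\kappa)^{1/18}.$$

*Proof.* Put $h(K)=K\ln(2en/K)$, which is increasing for $1\le K\le n$. There are at most $e^{h(K)}$ vectors in $\{0,\pm1\}^n$ with exactly $K$ nonzero entries. Markov's inequality gives the following union bound.

> (U) Suppose each of at most $e^{h(K)}$ random variables $Y$ satisfies $\mathbb Ee^Y\le e^t$. Then all of them are at most $t+4h(K)$, except with probability $e^{-3h(K)}\le(2en)^{-3}$.

We apply (U) at most $3n^2$ times, which gives the stated probability. Every variable below involves at most $\kappa$ items, so these items are independent. By Lemma 3 and the independence of tracks, for a fixed item and a fixed set $U$ of cells in a group,
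$$\mathbb E\,2^{\text{number of visits to }U}\le e^{2|U|/B}.\tag{5}$$

**Part (i).** By monotonicity it suffices to treat $|X|=K=\lfloor gS\rfloor$. Expose the items of $X$ one at a time. The sum in (i) counts visits to cells that earlier items have visited, and there are at most $KD$ such cells. By (5), the expectation of 2 raised to this sum is at most $\exp(2K^2D/B)$. By (U), for every $X$ the sum is at most
$$C\big(K^2D/B+h(gS)\big)\le C\big(DS/g^2+gST\big)\le CDS/g^2.$$
Here we used $B\ge Sg^4$, $h(gS)\le CgS\ell\log g$, and $D\ge g^5T$. This proves (i) for large $g_0$.

**Part (ii).** Fix $b$, and write $K=K_b$, $h=h(K)$ and $\theta=K/\kappa\le1$. Then
$$K\ell\ln2\le h\le2K\ell\ln(e/\theta).\tag{6}$$
The left side of (ii) is convex in $w$. So we may assume that $w$ is an extreme point of $P_K$, that is, a sign vector with support $X$ of size $K$.

Consider first a group with $K\le gS$. Since $\eta_c(w)\le\Lambda_c(X)$ and $s_a>S/g$, part (i) gives $\nu_a(w)\le2$ for all its rounds. Such groups contribute nothing.

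Call the other groups *far*. In a far group,
$$S<K/g,\qquad\text{equivalently}\qquad 1/g<\theta^{1/9}.\tag{7}$$
For each far group define $\Lambda^*=\lceil3K/B+10\log g\rceil$. In each cell, call the first $\Lambda^*$ items of $X$ that visit it *regular*, and the remaining ones *overflow*.

*Overflow.* The total overflow in a far group is
$$\Omega=\sum_c(\Lambda_c(X)-\Lambda^*)_+=\max_U\sum_{c\in U}(\Lambda_c(X)-\Lambda^*).$$
By (5), (3), (6) and (7),
$$\mathbb E\,2^\Omega\le\sum_U\big(e^{2K/B}2^{-\Lambda^*}\big)^{|U|}\le(1+g^{-10})^{BD}\le e^{CS\ell}\le e^{Ch}.$$
By (U), we may assume that for every $X$ and every far group,
$$\Omega\le Ch.\tag{8}$$

*Regular items.* Condition on the walks of the items of $X$. Let $\xi_{c,\rho}$ be the contribution of the regular items to row $\rho$ of $(\Phi w)_c$. These variables are independent, and each is a sum of at most $\Lambda^*$ random signs. With $\zeta$ an independent standard Gaussian,
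$$\mathbb E\,e^{\xi^2/(4\Lambda^*)}=\mathbb E\,e^{\zeta\xi/\sqrt{2\Lambda^*}}\le\mathbb E\,e^{\zeta^2/4}=\sqrt2.$$
Put $Z_c=\sum_\rho\xi_{c,\rho}^2/\Lambda^*$. Let $V$ be the sum of the $u=\lfloor S\rfloor D$ largest values $Z_c$ in the group. Since $B\le\kappa=Sg^{10}$,
$$\mathbb E\,e^{V/4}\le\binom{BD}{u}2^{uL/2}\le e^{\bar V/4},\qquad\text{where }\bar V=CSDL\log g.$$
It follows that $\mathbb E\exp((V-\bar V)_+/4)\le2$.

The groups are independent, and $2^J\le n\le e^h$. One application of (U) therefore shows that, for every sign vector $w$ with $K$ nonzero entries,
$$\sum_{j\text{ far}}(V_j-\bar V_j)_+\le20h.\tag{9}$$
The entropy $h$ is paid once here for all groups together. This is what keeps the final approximation factor constant.

*Summing within a far group.* By Cauchy–Schwarz,
$$\eta_c(w)\le\sqrt{\Lambda^*Z_c/L}+(\Lambda_c(X)-\Lambda^*)_+.$$
Sort the numbers $\sqrt{\Lambda^*Z_c/L}$ as $f_1\ge f_2\ge\cdots$, and let $\bar f_t$ be the average of the first $t$. By (8),
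$$\nu_a(w)\le\bar f_{s_aD}+Ch/(s_aD).$$
The sequence $\bar f_t$ is nonincreasing. The intervals $(s_aD/2,\,s_aD]$, for the rounds of this group, are disjoint and lie in $(0,u]$. Hardy's inequality therefore gives
$$\sum_a s_aD\,\bar f_{s_aD}^{\,2}\le2\sum_{t\le u}\bar f_t^{\,2}\le8\sum_{t\le u}f_t^2=8\Lambda^*V/L.$$
Over the same rounds, $\sum_a1/s_a\le2/\max(1,S/g)\le2M^2/\kappa$. Using $V\le\bar V+(V-\bar V)_+$, we obtain
$$\sum_a s_a\nu_a(w)^2\le C\Big(\Lambda^*S\log g+\frac{\Lambda^*}{DL}(V-\bar V)_++\frac{h^2}{\kappa T^2}\Big).\tag{10}$$

*Summing over the far groups.* The weight $(s_a/\kappa)^\alpha$ is at most $g^{-\alpha}\le1$. Also $\Lambda^*\le3K/B+11\log g$. We bound the weighted total of each term in (10).

- By (7) and $B\ge Sg^4$, the first term is at most
$$CKg^{-1}\log^2g\le CK\theta^{1/18}g^{-1/2}\log^2g.$$
By (4), its total is at most $CK\theta^{1/18}$.

- By the definitions of $B$ and $D$, and by (7),
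$$g^{-\alpha}\frac{\Lambda^*}{DL}\le\frac{3K}{\kappa\ell}+\frac{11}{M\ell}\le\frac{C\theta^{5/9}}\ell.$$
By (9) and (6), the second term has weighted total at most $CK\theta^{5/9}\ln(e/\theta)$.

- By $T\ge\ell\log g$, (4) and (6), the third term has total at most $CK\theta\ln^2(e/\theta)$.

Each total is at most $CK\theta^{1/18}$. ∎

From now on, fix a matrix that satisfies Proposition 5 and the bound on the index in Section 4. The only randomness left is the decoder's.

## 6. One round of decoding

**Lemma 6.** Let $1\le a\le A$. Suppose that $y=\Phi(u+w)$, where $u$ has at most $2s_{a-1}$ nonzero entries and $w$ is arbitrary. From $y$ one can compute a vector $z'$ with at most $2s_{a-1}$ nonzero entries such that $u-z'=u'+e$, where
$$|\operatorname{supp}u'|\le2(s_a-1),\qquad e\in\tau P_{K_a},\qquad\tau=(128/\delta)\,\nu_a(w).$$
A deterministic algorithm does this using all tracks of the group of round $a$. A randomized algorithm uses $O(\log n)$ of these tracks and fails with probability at most $n^{-3}$.

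*Proof.* **Algorithm.** Process each track that is used as follows.

1. In each cell $c$, let $F(c)$ be a label $\lambda$ that maximizes $\sum_{\rho\in I_\lambda}|y_{c,\rho}|$.
2. Apply Lemma 4 to $F$, and convert the resulting pairs into a list of items.
3. Estimate each listed item $i$ by the median of $\frac2L\langle\Phi_{c,i},y_c\rangle$ over its $T$ cells. Here $\Phi_{c,i}$ is the part of column $i$ in cell $c$. Estimate every other item by 0.

Let $z$ be the coordinatewise median of these estimates over the tracks used. Let $z'$ keep the $2s_{a-1}$ entries of $z$ of largest magnitude.

**Few items are bad.** Put $\eta=8\nu_a(w)/\delta$. A cell visited by $i$ is *spoiled for $i$* if it is visited by an item of $\operatorname{supp}u\setminus\{i\}$, or if $\eta_c(w)>\eta$. Call $i$ *bad* if more than $\delta D/4$ of its cells in the group are spoiled.

Suppose there were a set $X$ of $s_a$ bad items. The set $Y=X\cup\operatorname{supp}u$ has size at most $3Rs_a\le gS$. By Proposition 5(i), the number of visits by items of $Y$ to cells with $\Lambda_c(Y)\ge2$ is at most $\delta DS/(8g)\le\delta Ds_a/8$. So more than $\delta Ds_a/8$ spoiled visits by $X$ go to cells with $\Lambda_c(Y)=1$. These cells are distinct, and each has $\eta_c(w)>\eta$. Hence $\nu_a(w)>\delta\eta/8=\nu_a(w)$, a contradiction. There are therefore at most $s_a-1$ bad items.

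**The other items are estimated well.** Suppose $i$ is not bad. In at least three quarters of the tracks, at most $\delta T$ of its cells are spoiled. Consider such a track. In an unspoiled cell,
$$y_c=u_i\Phi_{c,i}+(\Phi w)_c,\qquad\|(\Phi w)_c\|_1\le L\eta.$$
So if $i$ is listed, its estimate is within $2\eta$ of $u_i$.

In an unspoiled cell, the score of the true label of $i$ exceeds every other score by at least $L|u_i|/8-L\eta$. If $|u_i|>8\eta$, all unspoiled cells therefore yield the true label, and $i$ is listed by Lemma 4. Thus, whether or not $i$ is listed, the track's estimate is within $8\eta$ of $u_i$.

The median over all tracks consequently satisfies $|z_i-u_i|\le8\eta$. By Hoeffding's inequality and a union bound, the same holds for all items that are not bad when we use $C\log n$ independently sampled tracks, except with probability $n^{-3}$.

**Truncation.** Let $Z$ be the set of $2s_{a-1}$ indices kept. Let $X\supseteq\operatorname{supp}u$ be a set of the same size. An entry of $u-z'$ of magnitude greater than $16\eta$ belongs to a bad item or lies in $X\setminus Z$.

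Suppose such an entry $i\in X\setminus Z$ is not bad. Then $|z_i|>8\eta$. Every $i'\in Z\setminus X$ then has $|z_{i'}|>8\eta$ and $u_{i'}=0$, so it is bad. In this case $|X\setminus Z|=|Z\setminus X|\le s_a-1$.

In either case, at most $2(s_a-1)$ entries of $u-z'$ exceed $16\eta=\tau$ in magnitude. Put these entries in $u'$ and the rest in $e$. The vector $e$ has at most $4s_{a-1}=K_a$ nonzero entries, so $e\in\tau P_{K_a}$. ∎

## 7. Proof of Theorems 1 and 2

The decoder starts with $\hat x=0$. For $a=1,\dots,A$, it applies Lemma 6 to $\Phi x-\Phi\hat x$ and adds the result to $\hat x$. The output has at most $\sum_a2s_{a-1}=O(k)$ nonzero entries.

**Running time.** We compute $\Phi\hat x$ only on the tracks that are used, at cost $\tilde O(k)$ per track. A track has $BTL=\tilde O(k)$ rows. Its list is found, and the listed columns are computed in a batch, in time $\tilde O(k)$ for Theorem 1 and $\tilde O(k^{1+\beta})$ for Theorem 2. All estimates are stored as sparse vectors and combined by sorting.

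There are $A\le\log n$ rounds. Each uses $O(\log n)$ tracks in the randomized decoder, and at most $2\sqrt\kappa$ tracks in the deterministic decoder. This gives the stated running times. The randomized decoder uses fresh coins in each round, so it fails with probability at most $An^{-3}\le n^{-2}$.

**Decomposing the error.** Write $\sigma=\sigma_k(x)$. Let $u_0$ consist of the $2k$ largest entries of $x$, and put $e_0=x-u_0$ and $\tau_0=\sigma/k$. Then $\|e_0\|_\infty\le\sigma/k$ and $\|e_0\|_1\le\sigma$, so $e_0\in\tau_0P_{K_0}$.

In round $a$, apply Lemma 6 with $u=u_{a-1}$ and $w=e_0+\dots+e_{a-1}$. By induction, after round $a$,
$$x-\hat x=u_a+e_0+\dots+e_a,\qquad|\operatorname{supp}u_a|\le2(s_a-1),\qquad e_a=\tau_aw_a,\quad w_a\in P_{K_a}.$$
Since $s_A=1$, we have $u_A=0$. The final error is therefore $\sum_{a=0}^Ae_a$.

**Bounding the $\tau_a$.** Put $C_1=128/\delta$. Since $\nu_a$ is a seminorm,
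$$\tau_a\le C_1\sum_{b<a}\tau_b\,\nu_a(w_b)\qquad(a\ge1).$$
Define $\omega_a=s_a^{1/2}(s_a/\kappa)^{\alpha/2}$ and $E_a=\omega_a\tau_a$. For $b<a$ we have $\omega_a/\omega_b\le R^{-(a-b)/2}$. Hence, for $a\geq1$,
$$E_a\le2C_1\sum_{b<a}R^{-(a-b)/2}E_b+C_1\sum_{b<a}\tau_b\,\omega_a(\nu_a(w_b)-2)_+.\tag{11}$$
By Proposition 5(ii), $K_b=4Rs_b$ and $\alpha\le1/36$,
$$\Big(\sum_{a\ge1}\omega_a^2(\nu_a(w_b)-2)_+^2\Big)^{1/2}\le CR\,s_b^{1/2}(s_b/\kappa)^{1/36}\le CR\,\omega_b\,(s_b/\kappa)^{1/72}.$$
Since $s_b/\kappa=R^{-b}g_0^{-10}$, we also have $\sum_b(s_b/\kappa)^{1/72}\le Cg_0^{-1/8}$.

Take $\ell_2$ norms over $a$ in (11) and use the triangle inequality. For $E=(E_0,\dots,E_A)$ this gives
$$\|E\|_2\le E_0+\Big(\frac{2C_1}{\sqrt R-1}+CC_1R\,g_0^{-1/8}\Big)\|E\|_2.$$
Choose $R$ so that the first term in the bracket is at most $1/4$. Then choose $g_0\ge 4R$ so that the second term is at most $1/4$ and Proposition 5 applies. Both are absolute constants. As $s_0\le Rk$, we conclude that
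$$\|E\|_2\le2E_0\le2\sqrt{R/k}\;\sigma.\tag{12}$$

**Theorem 1.** Here $\alpha=0$. For $b\le a$,
$$|\langle e_a,e_b\rangle|\le\|e_a\|_1\|e_b\|_\infty\le K_a\tau_a\tau_b=4R\cdot R^{-(a-b)/2}E_aE_b.$$
By Cauchy–Schwarz and (12),
$$\|x-\hat x\|_2^2\le8R\sum_{b\le a}R^{-(a-b)/2}E_aE_b\le16R\,\|E\|_2^2\le64R^2\,\sigma^2/k.$$

**Theorem 2.** Here $0<\alpha\le1/p-1/2$, so
$$\|e_a\|_p\le K_a^{1/p}\tau_a\le4R\,s_a^{1/p-1/2}(s_a/\kappa)^{-\alpha/2}E_a\le4R\,\kappa^{1/p-1/2}(s_a/\kappa)^{\alpha/2}\,\|E\|_2.$$
The factors $(s_a/\kappa)^{\alpha/2}$ decrease geometrically in $a$. Summing over $a$, and using (12) and $\kappa=O(k)$, gives $\|x-\hat x\|_p\le O_p(k^{1/p-1})\,\sigma$. ∎
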